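\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}
\newcommand{\on}{\operatorname}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\per}{\on{per}}
\newcommand{\thick}{\on{thick}}
\newcommand{\Ind}{\on{Ind}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbf{S}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{introex}{Example}

\title{Exact Lagrangians in quadric fibrations over surfaces via geometric models for Ginzburg algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

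\begin{document}
\maketitle

\begin{abstract}
We study the Calabi--Yau manifolds given by Lefschetz fibrations over a surface with fiber $T^*S^{n-1}$, $n\geq 3$, and classify their closed exact Lagrangians. For $n=3$, the case arising from quadratic differentials, every such Lagrangian is diffeomorphic to $S^3$ or to an $S^2$-bundle over $S^1$. In every dimension, it is isomorphic in the wrapped Fukaya category, in characteristic $2$, to the matching object of an embedded arc or of a simple closed curve in the surface. Nothing is assumed about Maslov classes, orientations or spin structures.

As a first step, we identify the partially wrapped Fukaya categories of these manifolds, in characteristic $2$, with the derived categories of the relative Ginzburg algebras of $n$-angulated surfaces.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the closed exact Lagrangians in a class of Calabi--Yau manifolds of complex dimension $n\geq 3$, which we call quadric fibrations. Such a manifold is the total space of a Lefschetz fibration over a surface with boundary, whose fiber is the affine quadric $T^*S^{n-1}$. For $n=3$, Smith \cite{Smi15} associated fibrations of this kind with quadratic differentials, and embedded the $3$-Calabi--Yau categories of \cite{BS15} into their Fukaya categories. Christ \cite{Chr21} constructed a partial geometric model for the derived categories of relative Ginzburg algebras, in which curves in the surface give rise to objects. He proposed to view these categories as partially wrapped Fukaya categories of quadric fibrations, and the objects as matching cycles.

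The purpose of this paper is to prove a converse to this construction. Curves account only for a small part of the objects of these categories, but they account for every closed exact Lagrangian. In dimension three, this determines which manifolds occur as such Lagrangians.

The argument compares two families. A closed exact Lagrangian $L$ gives one object for each local system on $L$. On the other hand, the wrapped Fukaya category is linear over a polynomial ring $k[t]$, and its fibers are Fukaya categories of surfaces, whose indecomposable objects depend on at most one parameter. The local systems on $L$ must therefore fit into two parameters. We turn this constraint into a classification.

We describe the wrapped Fukaya categories in Section~\ref{sec:1.1} and state the classification in Section~\ref{sec:1.2}. Earlier work is discussed in Section~\ref{sec:1.3}.

\subsection{Quadric fibrations and relative Ginzburg algebras}\label{sec:1.1}

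Let $\bS$ be a compact oriented surface with nonempty boundary and $\Delta\subset\bS$ a finite set. A quadric fibration $\bar Y\to\bS$ has critical values $\Delta$, all of its vanishing cycles are the zero section of $T^*S^{n-1}$, and its remaining monodromy is orthogonal. Placing stops over finitely many points of $\partial\bS$ gives a Liouville sector $Y$. The precise definition is in Section~\ref{sec:quadric}. Our first result is the equivalence anticipated in \cite[Section 1.3]{Chr21}, in characteristic $2$. It is an application of the sectorial descent of Ganatra--Pardon--Shende \cite{GPS24}.

\begin{introthm}[Theorem~\ref{thm:ginzburg}]\label{intro1}
Let $\mathcal T$ be an $n$-valent spanning graph of a marked surface, with relative Ginzburg algebra $\mathscr G_{\mathcal T}$ over a field of characteristic $2$. Let $Y$ be a quadric fibration over the thickening of $\mathcal T$, with a critical value at each vertex and a stop at each external edge. For a suitable grading of $Y$, there is an equivalence $\W(Y)\simeq\per\mathscr G_{\mathcal T}$.
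\end{introthm}

The same gluing gives a small model $G$ for $\W(Y)$. It is a dg algebra over $k[t]$, whose quotient $G/t$ is a gentle algebra of the punctured surface $\bS\setminus\Delta$. A closed curve $\gamma$ in $\bS\setminus\Delta$ and a scalar $\lambda$ define a band complex $M_\gamma(\lambda)$ over $G/t$. We call its restriction $i_*M_\gamma(\lambda)$ to $G$ the \emph{matching object} of $\gamma$. It plays the role of the object with local value $k$ in \cite{Chr21}.

\subsection{The classification of exact Lagrangians}\label{sec:1.2}

\begin{introthm}[Theorem~\ref{thm:main}]\label{intro2}
Let $n\geq3$, let $L\subset\bar Y$ be a closed connected exact Lagrangian, and let $H$ be the image of $\pi_1(L)\to\pi_1(\bS)$. Then one of the following holds.
\begin{enumerate}[(1)]
\item $H$ is trivial, $L$ is a mod $2$ homology sphere, and $\pi_1(L)$ has no nontrivial finite quotient. In the Fukaya category, $L$ is isomorphic to the matching sphere of an embedded arc joining two points of $\Delta$.
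\item $H\cong\Z$ is generated by a simple closed curve $\gamma\subset\bS\setminus\Delta$, the mod $2$ Betti numbers of $L$ are those of $S^1\times S^{n-1}$, and every finite quotient of $\pi_1(L)$ factors through $H$. In the ungraded wrapped Fukaya category, $L$ is isomorphic to a matching object of $\gamma$.
\end{enumerate}
\end{introthm}

\begin{introthm}[Corollary~\ref{cor:3}]\label{intro3}
Let $n=3$. Every closed connected exact Lagrangian $L\subset\bar Y$ is diffeomorphic to $S^3$, to $S^1\times S^2$, or to the nonorientable $S^2$-bundle over $S^1$. The map $\pi_1(L)\to\pi_1(\bar Y)$ is injective.
\end{introthm}

\begin{introex}
The skeleton of a quadric fibration is a sphere bundle over a graph, with a disc attached for each point of $\Delta$. Over an embedded path between two points of $\Delta$, it contains an exact Lagrangian sphere. Over an embedded cycle, it contains an exact Lagrangian sphere bundle, which is orientable or not according to the monodromy. All three manifolds in Theorem~\ref{intro3} thus occur. The Maslov class of the sphere bundle is the winding number of the cycle, and need not vanish.
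\end{introex}

We indicate the limits of these results. For $n\geq4$ we do not determine the homotopy type of $L$, and in no dimension do we determine its Hamiltonian isotopy class. We also do not decide which simple closed curves occur in case (2). Table~\ref{table} lists the main steps.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|c|c}
Type of result & Dimension & Section\\\hline
$\W(Y)\simeq\per\mathscr G_{\mathcal T}$ in characteristic $2$ & $n\geq3$ & \ref{sec:descent}\\
The image of $\pi_1(L)$ in $\pi_1(\bS)$ is cyclic & $n\geq3$ & \ref{sec:base}\\
The Maslov class vanishes on loops contractible in $\bar Y$ & $n\geq3$ & \ref{sec:base}, \ref{sec:maslov}\\
$L$ is isomorphic to a matching sphere or matching object & $n\geq3$ & \ref{sec:classification}\\
The diffeomorphism type of $L$ & $n=3$ & \ref{sec:proof}
\end{tabular}
\caption{The main results and their settings.}\label{table}
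\end{table}

\subsection{Remarks on the relation to earlier work}\label{sec:1.3}

In cotangent bundles, closed exact Lagrangians have vanishing Maslov class and are homotopy equivalent to the base, by Abouzaid and Kragh \cite{Abo12,Kra13}, see also \cite{HK24}. Abouzaid--Smith \cite{AS12} classified the exact Lagrangians of vanishing Maslov class in the $A_2$ Milnor fibers, and Smith--Wemyss \cite{SW23} treated double bubble plumbings. The idea of controlling $\pi_1(L)$ by local systems on $L$ comes from \cite{Abo12,AS12}. For the Milnor fibers of type $A$, which are the quadric fibrations over a disc, Seidel \cite{Sei12} obtained restrictions on homology classes by equivariant methods. Dilations exclude aspherical Lagrangians \cite{SS12}. Our treatment of graded Lagrangians over a disc follows Hara--Wemyss \cite{HW22}. The main concern of this paper is a base of arbitrary topology. For $n=3$, the symplectic mapping class groups of such fibrations are studied in \cite{KSW26}. Exact Lagrangians with nonzero Maslov class in related manifolds are constructed in \cite{Hus25}.

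Calabi--Yau categories of surfaces are viewed as deformations of Fukaya categories of surfaces by Haiden \cite{Hai24}, and the effect of inverting $t$ is studied by Christ \cite{Chr22b}. We use the classification of strings and bands \cite{BM03,HKK17,OPS18}, and one fact about thick subcategories containing crossing bands. Thick subcategories generated by strings were classified by Page \cite{Pag25}. The supports in Section~\ref{sec:supports} are a form of the functorial filtration method, modeled on the persistence diagrams of \cite{CSGO16}.

\subsection*{Structure of the paper}

In Section~\ref{sec:background}, we define quadric fibrations and state the results from Floer theory that we use. In Section~\ref{sec:gluing}, we compute their wrapped Fukaya categories. Section~\ref{sec:curves} concerns gentle algebras. In Section~\ref{sec:locsys}, we bound the image of $\pi_1(L)$ and control the Maslov class. The classification is completed in Section~\ref{sec:classification}.

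\subsection*{Notation and conventions}

We fix $n\geq3$ and an algebraically closed field $k$ of characteristic $2$ and of infinite transcendence degree. Gradings of algebras are homological, and $\Hom^j(X,X')=\Hom(X,X'[j])$. We put $K=k[u^{\pm1}]$ with $|u|=1$. Working over $K$ means forgetting gradings, and in that case we rescale by powers of $u$ without comment.

We write $\D(A)$ for the derived category and $\per A$ for the perfect modules. Wrapped Fukaya categories are closed under cones and summands. We denote by $\langle X\rangle_s$ the summands of $s$-step extensions of finite sums of shifts of $X$, and by $\thick(X)$ their union.

\section{Background from Floer theory}\label{sec:background}

In Section~\ref{sec:quadric}, we define quadric fibrations by gluing. In Section~\ref{sec:viterbo}, we recall how local systems on an exact Lagrangian embed into the modules over the wrapped Fukaya category.

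\subsection{Quadric fibrations}\label{sec:quadric}

\begin{definition}
Let $\mathcal T$ be a finite connected ribbon graph, possibly with external edges. Let $\bS$ be its thickening and $\Delta$ a set of univalent vertices. For a vertex $v\notin\Delta$, let $D_v$ be the disc with one stop for each halfedge at $v$, and put $Y_v=D_v\times T^*S^{n-1}$. For $v\in\Delta$, put $Y_v=T^*D^n$. Glue these Liouville sectors along the internal edges, using cotangent lifts of orthogonal maps of $S^{n-1}$. We call the resulting sector $Y$, and also its convex completion $\bar Y$, a \emph{quadric fibration} over $\bS$. The ends of the external edges are the \emph{stops} of $\bS$.
\end{definition}

The sector $T^*D^n$ is the local model $\sum z_i^2\colon\mathbb C^n\to\mathbb C$ with one stop. Hence $\bar Y$ is the Weinstein manifold obtained from a $T^*S^{n-1}$-bundle over $\bS$ by attaching a Lefschetz handle for each point of $\Delta$. It does not depend on the stops, which we may thus add or remove. We have $\pi_1(\bar Y)=\pi_1(\bS)$. Gradings of $\bar Y$ correspond to line fields on $\bS$, and form a torsor over $H^1(\bS;\Z)$. We always fix one. Changing it by a class in $H^1(\bS;\Z)$ changes the Maslov class of a Lagrangian by the pullback of that class.

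If $\bS$ is a disc and $|\Delta|\geq2$, then $\bar Y$ is the Milnor fiber of type $A_{|\Delta|-1}$. If $\bS$ is a disc and $|\Delta|\leq1$, then $\bar Y$ is $\mathbb C\times T^*S^{n-1}$ or $\mathbb C^n$, and contains no closed exact Lagrangian.

\begin{lemma}\label{lem:lift}
Let $L\subset\bar Y$ be a closed connected exact Lagrangian, and $H$ the image of $\pi_1(L)$ in $\pi_1(\bS)$. The covering of $Y$ corresponding to $H$ contains a quadric fibration $Y_1$ over a surface $\bS_1$ with $\pi_1(\bS_1)=H$, such that $L$ lifts, after a Hamiltonian isotopy, to the interior of $Y_1$.
\end{lemma}

\begin{proof}
The Liouville flow moves $L$ into the interior of $Y$. Its lift is compact, and so meets finitely many of the pieces $Y_v$ of the covering. Choose a finite connected subgraph of the covering graph which contains these vertices and their neighbors and carries $H$. Regard the edges leaving it as external.
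\end{proof}

\subsection{Local systems on exact Lagrangians}\label{sec:viterbo}

Let $L\subset\bar Y$ be a closed connected exact Lagrangian, with Maslov class $\mu\colon\pi_1(L)\to\Z$. Let $R^\mu$ be the dg algebra $C_*(\Omega L;\F)$, with the degree on the component of a loop $g$ raised by $\mu(g)$. The wrapped Fukaya category of $T^*L$, with the grading induced from $\bar Y$, is $\per R^\mu$. Indeed, the case of the standard grading is \cite[Example 1.36]{GPS24}, and changing the grading shifts each chord according to its homotopy class.

Sylvan \cite[Section 1.2]{Syl19} proved that the Viterbo functor from a Weinstein manifold to a Liouville subdomain which is itself Weinstein is a homological epimorphism. This means that restriction of modules along it is fully faithful. Removing stops is a localization \cite[Theorem 1.20]{GPS24}. Applied to a Weinstein neighborhood of $L$, these results give the following.

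\begin{theorem}[\cite{Syl19,GPS24}]\label{thm:sylvan}
There is a functor $\W(Y)\to\per R^\mu$, defined over $\F$, such that the restriction functor
\[\Phi\colon\D(R^\mu)\longrightarrow\D(\W(Y))\]
is fully faithful. The same holds after any extension of scalars.
\end{theorem}

We have $R^\mu\otimes K\cong C_*(\Omega L;\F)\otimes K$. A local system $E$ of $k$-vector spaces on $L$ thus gives a module $L_E=\Phi(E\otimes K)$ over $\W(Y)\otimes K$, and
\begin{equation}\label{eq:homs}
\Hom^*(L_E,L_{E'})\cong H^*(L;\Hom(E,E'))\otimes K.
\end{equation}
If $\mu=0$, then $L_E$ and \eqref{eq:homs} are defined over $k$, with gradings. If $E$ has finite rank, then $L_E$ is a proper module. It is the module represented by the brane $(L,E)$, since the Viterbo functor preserves morphisms into compact branes in the subdomain. We identify $L$ with $L_k$.

The modules over $R^\mu$ have a \emph{stalk}, namely the underlying complex. Its homology is a cohomological functor which detects zero objects, and it carries an action of $\pi_1(L)$.

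\section{Wrapped Fukaya categories from gluing}\label{sec:gluing}

In Section~\ref{sec:descent}, we express $\W(Y)$ as a pushout and prove Theorem~\ref{intro1}. In Section~\ref{sec:model}, we derive the model used in the remainder of the paper. Throughout, $t$ has degree $n-2$.

\subsection{Relative Ginzburg algebras}\label{sec:descent}

Let $\bS^+$ be the surface $\bS$ with one further stop for each $z\in\Delta$, obtained by regarding the edge at $z$ as external. Let $\W(\bS^+)$ be its partially wrapped Fukaya category, graded by the chosen line field.

\begin{proposition}\label{prop:pushout}
Over $\F$, the category $\W(Y)$ is the homotopy pushout of
\[\W(\bS^+)\otimes\F[t]\longleftarrow\bigoplus_{z\in\Delta}\per\F[t]\xrightarrow{\ t\mapsto0\ }\bigoplus_{z\in\Delta}\per\F,\]
where the left functor includes the arcs around the new stops.
\end{proposition}

\begin{proof}
By sectorial descent \cite[Theorem 1.35]{GPS24}, $\W(Y)$ is the homotopy colimit of the diagram which assigns $\W(Y_v)$ to each vertex and $\W(T^*S^{n-1})$ to each edge. Cotangent fibers give $\W(T^*S^{n-1})\simeq\per\F[t]$ and $\W(T^*D^n)\simeq\per\F$. For $v\notin\Delta$, the K\"unneth formula of \cite{GPS24} gives $\W(Y_v)\simeq\W(D_v)\otimes\F[t]$.

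As $\F[t]$ is free, a functor out of it is determined up to isomorphism by an object and by the class of the image of $t$. An orthogonal map preserves the cotangent fibers and the only nonzero class of degree $n-2$, so it acts as the identity. The functor to $\W(T^*D^n)$ maps the fiber to the fiber, and $t$ to zero for degree reasons. The diagram has no composable arrows, so there are no coherences to check. Away from $\Delta$, it is therefore the tensor product of $\F[t]$ with the diagram computing $\W(\bS^+)$.
\end{proof}

Given an $n$-valent spanning graph $\mathcal T$ as in \cite{Chr21}, let $\mathcal T^+$ be obtained by attaching to each vertex an edge ending in a new univalent vertex. Let $\Delta$ be the set of new vertices.

\begin{theorem}\label{thm:ginzburg}
Let $Y$ be a quadric fibration defined by $\mathcal T^+$ and $\Delta$. For a suitable grading of $Y$, there is an equivalence $\W(Y)\simeq\per\mathscr G_{\mathcal T}$ over any field of characteristic $2$.
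\end{theorem}

\begin{proof}
It suffices to work over $\F$. By \cite[Theorem 1]{Chr21}, $\D(\mathscr G_{\mathcal T})$ is the category of global sections of a perverse schober on $\mathcal T$. Its generic stalk is $\D(\F[t])$, and its spherical functor at each vertex is the restriction $\phi^*$ along $\phi\colon\F[t]\to\F$. Its gluing maps $t\mapsto\pm t$ are trivial in characteristic $2$. This schober is the contraction of a schober on $\mathcal T^+$ which is singular only at $\Delta$. The two have the same global sections \cite[Proposition 4.28]{Chr22}.

Pass to left adjoints, which turns the limit into a colimit. At a point of $\Delta$, we obtain extension of scalars along $\phi$. At any other vertex, we obtain $\D(\F[t])$ tensored with the Fukaya category of a disc, together with the inclusions of its boundary arcs. Up to shifts along the edges, this is the diagram in the proof of Proposition~\ref{prop:pushout}. These shifts define a class in $H^1(\bS;\Z)$, which we remove by changing the grading. The theorem follows by passing to compact objects.
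\end{proof}

\subsection{A model over the polynomial ring}\label{sec:model}

From now on, every boundary component of $\bS$ contains a stop. We contract each boundary interval between two stops to a \emph{marked point}. A system of disjoint arcs between marked points is then a ribbon graph, with a linear order on the halfedges at each vertex. Its \emph{gentle algebra} has a basis consisting of an idempotent for each arc, and an element $(h,h')$ for each pair $h<h'$ of halfedges at the same marked point. The composite of $(h,h')$ and $(h',h'')$ is $(h,h'')$, and all other products of such elements vanish.

\begin{construction}
Choose arcs cutting $\bS^+$ into polygons with exactly one stop each. We require that they include, for every $z\in\Delta$, the arc $b_z$ which cuts off the new stop. Their gentle algebra $A$, graded by the line field, satisfies $\W(\bS^+)\simeq\per A$, see \cite{HKK17,LP20}.

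Regard the same arcs as a system in $\bS\setminus\Delta$, in which $b_z$ is a loop around $z$. Its gentle algebra $J$ is obtained from $A$ by freely adjoining a loop $\epsilon_z$ at each $b_z$, subject to $\epsilon_z^2=0$. We give $\epsilon_z$ degree $n-1$. Omitting the $b_z$ gives a system in $\bS$, with gentle algebra $J'\subset J$. Finally, let
\[G=J[t],\qquad d\epsilon_z=t\,b_z,\]
where $t$ is central, $b_z$ also denotes the idempotent, and $d$ vanishes on $A[t]$.
\end{construction}

\begin{proposition}\label{prop:model}
There is an equivalence $\W(Y)\simeq\per G$. The dg algebra $G$ is smooth, $G/t=J$, and $G[t^{-1}]$ is Morita equivalent to $J'[t^{\pm1}]$.
\end{proposition}

\begin{proof}
The diagram in Proposition~\ref{prop:pushout} is $\F[t]$-linear, and forgetting this structure preserves colimits. Resolve $\F$ by the Koszul algebra $\F[t,\epsilon]/(\epsilon^2)$ with $d\epsilon=t$. Both $A[t]$ and the Koszul algebras are free over $\F[t]$, also modulo their idempotents. Their amalgamated free product is therefore the homotopy pushout, and it equals $G$. A finite colimit of dg categories of finite type is of finite type, hence smooth \cite{TV07}.

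After inverting $t$, the objects $b_z$ are contractible. The remaining objects span $J'[t^{\pm1}]$. The differential vanishes there, because an arrow of $A$ entering $b_z$ and an arrow leaving it have composite zero.
\end{proof}

For $c\in k$, we denote by $i_c^*\dashv i_{c*}$ the adjunction given by the map $G\otimes K\to(G\otimes K)/(t-c)$. The target is $J\otimes K$ for $c=0$, and is Morita equivalent to $J'\otimes K$ otherwise. For $c=0$ we omit the index, and the adjunction is then also defined with gradings. The Koszul resolution gives
\begin{equation}\label{eq:koszul}
i_{c*}i_c^*X\cong\on{cone}(t-c\colon X\to X)
\end{equation}
and, for $M\in\D(J)$, an exact triangle
\begin{equation}\label{eq:triangle}
M[n-1]\longrightarrow i^*i_*M\longrightarrow M\longrightarrow M[n].
\end{equation}
Since $G$ is smooth, proper modules are perfect. In particular $i_c^*L_E$ is perfect if $E$ has finite rank.

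The grading of $J$ corresponds to a line field on $\bS\setminus\Delta$. Normalize the winding number $w$ to be $2$ on a small circle around a regular point. Since $|\epsilon_z|=n-1$, it equals $n$ on a small circle around $z$. The Poincar\'e--Hopf theorem gives:
\begin{enumerate}
\item[(W1)] A simple closed curve bounding a disc with $r$ points of $\Delta$ has winding number $\pm(2+r(n-2))$, which is nonzero.
\item[(W2)] The winding numbers of two curves bounding an annulus with $r$ points of $\Delta$ differ by $\pm r(n-2)$.
\end{enumerate}

The following naturality is needed only to identify $L$ as an object in case (2) of Theorem~\ref{intro2}, and to show that $\gamma$ is simple.

\begin{lemma}\label{lem:natural}
\begin{enumerate}[(1)]
\item Tensoring with a rank one local system on $\bS$ corresponds to rescaling the paths of $G$ by its holonomy.
\item In Lemma~\ref{lem:lift}, choose $\bS_1$ to be a union of lifted polygons with their points of $\Delta$, and let $p\colon G_1\to G$ be the induced functor between the models. Then induction along $p$ maps the lift of $L$ to $L$, and commutes with $i^*$ and $i_*$.
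\end{enumerate}
\end{lemma}

\begin{proof}
The objects of $G$ are represented by contractible Lagrangians, namely arcs times cotangent fibers. Each Floer generator between them thus has a homotopy class of paths in $\bS$. These classes are respected by the $A_\infty$-operations and by inclusions of sectors. All identifications in Proposition~\ref{prop:pushout} were made over contractible pieces. Hence Proposition~\ref{prop:model} respects the grading by the fundamental groupoid of $\bS$. This gives (1), and shows that a covering of $Y$ is modeled by the corresponding covering category of $G$.

The Floer complex of an object of $G$ with $L$ is the direct sum of the Floer complexes of its lifts with the lift of $L$. This is the first claim of (2). The second holds because $p$ is $k[t]$-linear.
\end{proof}

\section{Curves from objects}\label{sec:curves}

In this section, $J$ is the gentle algebra of one of the two arc systems above, in $\Sigma=\bS\setminus\Delta$ or in $\Sigma=\bS$. The coefficients are in a graded field $\mathbb K$, equal to $k$ or $K$. We recall the indecomposable objects in Section~\ref{sec:bands}. In Section~\ref{sec:supports}, we attach a support to an arbitrary module, and in Section~\ref{sec:crossings} we use it to study crossings.

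\subsection{Strings and bands}\label{sec:bands}

The universal cover of the arc system is a tree $\mathbb T$. Its vertex set $B$ lies on the boundary of the universal cover of $\Sigma$, and is thus cyclically ordered. Let $\tilde J$ be the covering category of $J$, whose objects are the edges of $\mathbb T$.

A reduced path in $\mathbb T$, finite or infinite, defines a \emph{string complex}. It is the direct sum of shifts of the projectives of the edges of the path, and its differential consists of the basis elements between consecutive edges. For $x\neq y\in B$, we denote by $M_{xy}$ the string complex of the path from $x$ to $y$, and also its image in $\per J$. It is defined up to shift.

Let $F\subset\mathbb T$ be a finite subtree. The full subcategory $\tilde J_F$ is the gentle algebra of a disc, and is derived equivalent to a quiver of type $A$. Call the intervals between cyclically consecutive vertices of $F$ the \emph{gaps} of $F$. We use the following standard facts, see \cite{HKK17,OPS18}.
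\begin{enumerate}
\item[(D1)] Every dg module over $\tilde J_F$, of any size, is a direct sum of shifts of the $M_{xy}$. The summands which occur are determined by the module.
\item[(D2)] Write $I_{\xi\eta}=M_{xy}$, where $\xi$ and $\eta$ are the gaps next to $x$ and $y$ on a fixed side. Then $\Hom^*(M_{x'y'},I_{\xi\eta})$ has rank one if the chord $\{x',y'\}$ separates $\xi$ from $\eta$, and vanishes otherwise.
\item[(D3)] For distinct $x,y,y'$, there is a nonzero morphism between $M_{xy}$ and $M_{xy'}$ in exactly one direction, given by the sense of rotation around $x$. Its cone is $M_{yy'}$.
\end{enumerate}

A \emph{closed curve} $\gamma$ is a primitive conjugacy class in $\pi_1(\Sigma)$, up to inversion, other than a loop around a puncture. Choose a representative $g$. Its axis $\ell\subset\mathbb T$ divides $B$ into two nonempty sides. Choose $x_i\in B$, $i\in\Z$, lying alternately on the two sides, with $x_{i+2}=gx_i$. Consider the chords $c_i=\{x_i,x_{i+1}\}$. By (D3), after renumbering, there are morphisms from $M_{c_1}$ to both $M_{c_0}$ and $M_{c_2}$. In $\per J$ they become two morphisms $\alpha,\beta\colon M_{c_1}\to M_{c_0}$, whose degrees differ by $\pm w(\gamma)$. Let $z$ be a variable of this degree. For a graded $\mathbb K[z^{\pm1}]$-module $V$, we define the \emph{band}
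\[M_\gamma(V)=\on{cone}\bigl(\alpha+z\beta\colon V\otimes M_{c_1}\to V\otimes M_{c_0}\bigr).\]
We write $M_\gamma(\lambda)$ if $V$ has rank one and $z$ acts by $\lambda\in k^\times$.

We fix the $x_i$ as follows. If $\ell$ passes through vertices of both sides, we take them in order along $\ell$, and $M_\gamma(V)$ is the usual band complex. Otherwise, we take every second one on $\ell$ and the others adjacent to these. Then one of $\alpha,\beta$ is the identity on a projective summand, and cancelling it again leaves the usual band complex.

\begin{theorem}\label{thm:bands}
Every perfect dg module over $J\otimes\mathbb K$ is a finite direct sum of shifts of strings $M_{xy}$ and of bands $M_\gamma(V)$, with $V$ indecomposable of finite rank.
\end{theorem}

\begin{proof}
The graded case is well known \cite{BM03,HKK17,OPS18}, and periodic versions are in \cite{Chr22b,Win25}. We recall the reduction of \cite[Section 4]{HKK17}, to show that it applies to both choices of $\mathbb K$.

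Choose a minimal model $\bigoplus_eV_e\otimes P_e$, with $P_e$ the projectives, $V_e$ of finite rank, and differential in the radical. At each marked point, the differential turns the sum of the $V_e$ over the incident halfedges into a filtered complex. An isomorphism of models is a family of filtered isomorphisms whose diagonal blocks agree on the two halves of each arc. A filtered complex over a graded field is a direct sum of complexes of rank one and two. It is thus described by a flag in the space at each halfedge, together with isomorphisms between pairs of subquotients. These data form a representation of a net, also called a bunch of chains, in which the degree is only a label. The indecomposable representations of a net are strings and bands \cite[Section 4]{HKK17}. A band around a puncture is acyclic, and so does not occur in a minimal model of a perfect module.
\end{proof}

If $\mathbb K=k$, then bands of finite rank require $w(\gamma)=0$. If $V$ is indecomposable of finite rank with eigenvalue $\lambda$, then $M_\gamma(V)$ is an iterated extension of shifts of $M_\gamma(\lambda)$, and the cone of $z-\lambda$ on it is a sum of two such shifts. The two bands therefore generate the same thick subcategory.

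\subsection{Supports}\label{sec:supports}

A \emph{cut} is a compatible choice of a gap for every finite subtree, and a \emph{line} is a pair of distinct cuts. The two ends of an axis define a line. Lines and chords \emph{cross} if their ends interlace. Two closed curves cross if some of their axes do, and a closed curve is simple if it does not cross itself.

\begin{definition}
The \emph{support} of $Z\in\D(\tilde J)$ is the set of lines $\{\xi,\eta\}$ such that, for all sufficiently large $F$, a shift of $I_{\xi_F\eta_F}$ is a summand of $Z|_F$. The support of a $J$-module is that of its pullback.
\end{definition}

\begin{lemma}\label{lem:support}
\begin{enumerate}[(1)]
\item Every indecomposable summand of $Z|_F$ comes from a line in the support of $Z$.
\item For $V\neq0$, the support of $M_\gamma(V)$ is the set of axes of $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a module of finite rank over $\tilde J_F$, and let $r_{xy}$ be the rank of the morphisms from $M_{xy}$ into it, with $r_{xx}=0$. For gaps $\xi=(a,b)$ and $\eta=(a',b')$, the total multiplicity of $I_{\xi\eta}$ is $\frac12(r_{aa'}+r_{bb'}-r_{ab'}-r_{ba'})$ by (D2). Hence, for $F\subset F'$, the restriction of $I_{\xi'\eta'}$ from $F'$ to $F$ is $I_{\xi\eta}$, where $\xi\supset\xi'$ and $\eta\supset\eta'$, if these gaps are distinct. Otherwise it is zero. By (D1), every summand at level $F$ thus comes from one at level $F'$. Part (1) follows, as an inverse limit of nonempty finite sets is nonempty.

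The pullback of $M_\gamma(V)$ is the direct sum of $V\otimes M_\ell$ over the axes $\ell$ of $\gamma$, where $M_\ell$ is the infinite string complex. On $F$, the complex $M_\ell$ agrees with $M_{xy}$ for $x,y$ far out on $\ell$. Its support is thus $\{\ell\}$. Only finitely many of the axes separate two gaps of $F$, which gives (2).
\end{proof}

Fix $\gamma$, $g$, $\ell$ and the chords $c_i$ as above. For a $g$-equivariant module $Z$, put $U_i=\Hom^*(M_{c_i},Z)$. The morphisms between neighboring chords define a map $\bigoplus_{i\text{ even}}U_i\to\bigoplus_{i\text{ odd}}U_i$. Using $g$, we identify it with
\[\Theta=\alpha^*+z\beta^*\colon U_0[z^{\pm1}]\longrightarrow U_1[z^{\pm1}].\]
If $Z$ is a $J$-module, then $\Hom^*(M_\gamma(V),Z)$ vanishes if and only if $\Theta$ induces a bijection $\Hom(V,U_0)\to\Hom(V,U_1)$.

\begin{lemma}\label{lem:pencil}
\begin{enumerate}[(1)]
\item If no line in the support of $Z$ crosses $\ell$ or equals $\ell$, then $\Theta$ has an inverse which is a Laurent polynomial in $z$.
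\item If some line in the support crosses $\ell$, then $\alpha^*+\lambda\beta^*$ is not bijective for any $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The chords crossed by a line form an interval. Suppose that it is finite and nonempty, say $c_a,\dots,c_b$. Then the line ends between $x_{a-1}$ and $x_{a+1}$, and between $x_b$ and $x_{b+2}$. It thus crosses $\ell$ if and only if $a\equiv b$ modulo $2$. Every line crossing $\ell$ is of this form. For large $F$, the corresponding summand of $Z|_F$ contributes a space of rank one to each of $U_a,\dots,U_b$. The maps between them are isomorphisms by (D3), since the line does not cross the third sides of the triangles involved.

For (1), there is an $s$ such that no line in the support crosses $s$ consecutive chords. Otherwise, translating by $g$, we would find such lines agreeing with $\ell$ on any given $F$, and $\ell$ would lie in the support. Given finitely many indices, choose $F$ containing all chords within distance $s+1$ of them. By Lemma~\ref{lem:support}, each summand of $Z|_F$ contributing to these indices gives an interval with equally many even and odd terms. On it, $\Theta$ is triangular and bijective. So $\Theta$ is injective, and each element of $U_1$ has a preimage supported within distance $s$. This proves (1).

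For (2), suppose first that $a$ and $b$ are even. The summand has more even than odd terms, so there is a nonzero homogeneous $v(z)\in U_0[z^{\pm1}]$ with $\Theta v=0$. Dividing by a power of $z-\lambda$, we may assume $v(\lambda)\neq0$. Then $\alpha^*+\lambda\beta^*$ is not injective. If $a$ and $b$ are odd, the summand gives a nonzero $\varphi(z)\in U_1^\vee[z^{\pm1}]$ with $\varphi\Theta=0$. The same argument shows that $\alpha^*+\lambda\beta^*$ is not surjective.
\end{proof}

\subsection{Morphisms and thick subcategories from crossings}\label{sec:crossings}

\begin{proposition}\label{prop:homs}
Let $\gamma,\gamma'$ be closed curves and $V,V'$ arbitrary modules.
\begin{enumerate}[(1)]
\item If $\gamma\neq\gamma'$ do not cross, then $\Hom^*(M_\gamma(V),M_{\gamma'}(V'))=0$. If they cross, then $\Hom^*(M_\gamma(\lambda),M_{\gamma'}(\lambda'))\neq0$.
\item We have $\Hom^*(M_\gamma(V),M_\gamma(V'))\cong\on{Ext}^*_{\mathbb K[z^{\pm1}]}(V,V')\oplus U$. Here $U=0$ if $\gamma$ is simple, and $U\neq0$ if $\gamma$ is not simple and $V,V'$ have rank one.
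\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Lemmas~\ref{lem:support} and~\ref{lem:pencil}. For (2), split the pullback of $M_\gamma(V')$ equivariantly into $V'\otimes M_\ell$ and the sum over the other axes. For the first summand, all $U_i$ are copies of $V'$, and $\alpha^*,\beta^*$ are isomorphisms whose ratio is the action of $z$. This gives the standard complex computing $\on{Ext}^*_{\mathbb K[z^{\pm1}]}(V,V')$. Lemma~\ref{lem:pencil} applies to the second summand.
\end{proof}

\begin{proposition}\label{prop:crossing}
Let $\mathcal S\subset\per(J\otimes K)$ be a thick subcategory containing bands on two closed curves $\gamma,\gamma'$ which cross, possibly with $\gamma=\gamma'$. Then $\mathcal S$ contains $M_\gamma(\lambda)$ for every $\lambda\in k^\times$.
\end{proposition}

\begin{proof}
By Neeman's theorem \cite{Nee92}, it suffices to show that $\Hom^*(M_\gamma(\lambda),Z)=0$ for every $Z\in\D(J\otimes K)$ which is right orthogonal to $\mathcal S$. By Lemma~\ref{lem:pencil}(2), no line in the support of $Z$ crosses an axis of $\gamma$ or of $\gamma'$. In particular, no axis of $\gamma$ lies in the support. Now apply Lemma~\ref{lem:pencil}(1).
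\end{proof}

\section{Curves from local systems}\label{sec:locsys}

We fix a closed connected exact Lagrangian $L\subset\bar Y$ and write $\pi=\pi_1(L)$. In Section~\ref{sec:parameters}, we bound the number of parameters of a simple local system on $L$. In Section~\ref{sec:base}, we deduce that the image of $\pi$ in $\pi_1(\bS)$ is cyclic. Section~\ref{sec:maslov} treats the Maslov class over a disc.

\subsection{Parameters of local systems}\label{sec:parameters}

The functor $\Phi$ and the algebra $G$ are defined over $\F$. The automorphisms of $k$ thus act compatibly on local systems and on modules.

\begin{lemma}\label{lem:parameters}
Let $E$ be a simple local system of finite rank.
\begin{enumerate}[(1)]
\item The category $\thick(L_E)$ is generated by objects $i_{c*}M$, where $c\in k$ and $M$ is a string or a band $M_\gamma(\lambda)$.
\item Suppose that $i_{c*}M\in\thick(L_E)$ for such an $M$. Then every automorphism of $k$ which fixes $c$, and also $\lambda$ if $M$ is a band, fixes the isomorphism class of $E$.
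\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:homs}, some nonzero polynomial in $t$ acts by zero on $L_E$. So $L_E$ generates the same thick subcategory as the cones of $t-c$, for $c$ among its roots. Part (1) follows from \eqref{eq:koszul} and Theorem~\ref{thm:bands}.

For (2), write $i_{c*}M=\Phi(W)$ with $W\in\thick(E\otimes K)$. The homology of the stalk of $W$ is a nonzero representation of $\pi$, all of whose composition factors are isomorphic to $E$. An automorphism as in the statement fixes $i_{c*}M$, hence $W$, hence $E$, up to isomorphism.
\end{proof}

We call $E$ \emph{generic} if its isomorphism class is moved by some automorphism of $k$ over $\overline{\mathbb F}_2$.

\begin{corollary}\label{cor:generic}
If $E$ is simple, of finite rank and generic, then $i^*L_E$ is a direct sum of bands with transcendental eigenvalues, on simple closed curves no two of which cross.
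\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:parameters}(2) with $c=0$. It excludes strings and algebraic eigenvalues. If two of the curves crossed, Proposition~\ref{prop:crossing} would give $i_*M_\gamma(1)\in\thick(i_*i^*L_E)\subset\thick(L_E)$, which is also excluded.
\end{proof}

\subsection{The fundamental group of the base}\label{sec:base}

\begin{proposition}\label{prop:base}
Suppose that $\pi\to\pi_1(\bS)$ is surjective. Then $\bS$ is a disc or an annulus. If it is an annulus, then $H^1(\bS;\Z)\to H^1(L;\Z)$ is bijective.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:parameters}, the traces of a simple local system of finite rank are algebraic over a field $\F(c,\lambda)$. They thus have transcendence degree at most two. A free group of rank at least two has simple representations of rank two in which the traces of $a$, $b$ and $ab$ are algebraically independent, for two generators $a,b$. So $\bS$ is a disc or an annulus.

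Let $\bS$ be an annulus. It suffices to exclude a surjection $\pi\to\Z^2$. Suppose there is one, with covering $\hat L\to L$. Put $\Lambda=\F[\Z^2]$ and choose an embedding $\Lambda\subset k$. This defines a rank one local system $\xi$ whose traces have transcendence degree two. By Lemma~\ref{lem:parameters}, $\thick(L_\xi)$ is generated by objects $i_{c*}M_\gamma(\lambda)$ with $c$ and $\lambda$ algebraically independent. In particular $c\neq0$.

Choose one stop on each boundary component, so that $J'$ is the Kronecker algebra. Now forget the $k$-linear structure, and view $L_\xi$ as an ungraded module over $\F$. It is a Kronecker module over $\F[t^{\pm1}]$ in which the arrows are invertible. Every nonzero polynomial in $t$ and in the ratio $z$ of the arrows acts invertibly on it. It thus lies in a full subcategory equivalent to the ungraded derived category of the field $\F(t,z)$, which is semisimple. A nonzero endomorphism of $L_\xi$ therefore induces an isomorphism between two nonzero summands, and so is nonzero on the homology of the stalk.

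By Theorem~\ref{thm:sylvan} over $\F$, the endomorphisms of $L_\xi$ are given by $H^*(L;\on{End}_{\F}(k))$. The classes of positive degree act by zero on the stalk. Hence, for $j>0$,
\[0=H^j(L;\on{End}_{\F}(k))=\Hom_k\bigl(H_j(L;k\otimes_{\F}k),k\bigr).\]
Here $\Lambda$ acts on $k\otimes k$ through $g\mapsto\xi(g)\otimes\xi(g)^{-1}$. This module is faithfully flat. Indeed, it is faithfully flat over $\on{Frac}\Lambda\otimes\on{Frac}\Lambda$, which is a localization of the free $\Lambda$-module $\Lambda\otimes\Lambda$. A closed point $\eta$ of $\on{Spec}\Lambda$ is the image of the point $(\eta\xi,\xi)$ of this localization.

It follows that $H_j(\hat L;\F)=0$ for all $j>0$. So $L$ has the mod $2$ homology of the $2$-torus. This is impossible for a closed manifold of dimension $n\geq3$.
\end{proof}

\subsection{The Maslov class}\label{sec:maslov}

\begin{proposition}\label{prop:maslov}
If $\bS$ is a disc, then $\mu=0$.
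\end{proposition}

Suppose that $\mu(\pi)=N\Z$ with $N>0$, and let $\hat L\to L$ be the covering with fundamental group $\ker\mu$. In this section we work over $k$, with gradings. Let
\[\Ind\colon\D(C_*(\Omega\hat L;k))\longrightarrow\D(R^\mu\otimes k)\]
be the induction functor. The restriction of $\Ind(W)$ to $\hat L$ contains $W$ as a summand. The restriction of $X=\Ind(k)$ is $\bigoplus_jk[jN]$, which is also the product of these shifts. We first show that $X$ cannot generate its thick subcategory in a bounded number of steps.

\begin{lemma}\label{lem:level}
Suppose that $\Hom^j(X,X)$ is finite dimensional for all $j$. Then $\thick(X)\neq\langle X\rangle_s$ for every $s$.
\end{lemma}

\begin{proof}
By adjunction, $\Hom^j(X,X)=\prod_iH^{j+iN}(\hat L;k)$. So $C=C^*(\hat L;k)$ has finite dimensional cohomology. Let $d$ be its top degree. We have $d>0$, since otherwise $L$ would have the mod $2$ homology of a circle.

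Let $\mathcal U$ be the thick subcategory generated by the trivial local system on $\hat L$. Taking cochains gives an equivalence $\mathcal U\simeq\per C$. Suppose that $\thick(X)=\langle X\rangle_s$, and let $W\in\mathcal U$. Then $\Ind(W)\in\langle X\rangle_s$. Restricting to $\hat L$ and taking cochains, we find that $C^*(\hat L;W)$ is built in $s$ steps from $\prod_jC[jN]\cong\bigoplus_jC[jN]$. Since it is compact, it lies in $\langle C\rangle_s$, by \cite[Proposition 2.2.4]{BvdB03}.

Thus $\mathcal U$ is Ext-finite, idempotent complete and has a strong generator. By \cite[Theorem 1.3]{BvdB03}, every contravariant cohomological functor of finite type on $\mathcal U$ is representable. Applying this to the dual of the stalk, we obtain $W\in\mathcal U$ for which $H^*(\hat L;W)$ is one dimensional.

The cohomology sheaves of $W$ are unipotent local systems of finite rank. Let the first and last nonzero ones be $\mathcal H^a$ and $\mathcal H^b$. Then $H^a(\hat L;W)=H^0(\hat L;\mathcal H^a)\neq0$. Unipotent local systems have no cohomology above degree $d$, and $\mathcal H^b$ surjects onto the trivial one. Hence also $H^{b+d}(\hat L;W)=H^d(\hat L;\mathcal H^b)\neq0$. As $b+d>a$, this is a contradiction.
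\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:maslov}]
Suppose that $\mu\neq0$, and identify $X$ with $\Phi(X)$. Choose a single stop. The $b_z$ are then the only arcs, so that $t=d(\sum_z\epsilon_z)$ acts by zero on the homology of every $G$-module. Since $G$ is smooth, there is an $r$ such that every module is built from free modules in $r$ steps. Hence $t^r$ acts by zero on every $Z\in\D(G)$, and \eqref{eq:koszul} gives
\begin{equation}\label{eq:level}
Z\in\langle i_*i^*Z\rangle_r.
\end{equation}

Let $a\in k$ be transcendental and $\xi=a^\mu$. This local system is generic, so Corollary~\ref{cor:generic} describes $i^*L_\xi$. Now forget the action of $u$. Then $L_\xi$ becomes $\bigoplus_{j=0}^{N-1}X[j]$. By (W1), the variable $z$ has nonzero degree for each curve $\gamma$ which occurs, so $k[z^{\pm1}]$ is a graded field. Therefore $i^*L_\xi$ becomes a finite sum of shifts of the objects $M_\gamma(k[z^{\pm1}])$.

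By Proposition~\ref{prop:homs}, these objects are mutually orthogonal and their endomorphism rings are graded fields. The finite sums of their shifts thus form a thick subcategory $\mathcal E$. It contains $i^*Z$ for all $Z\in\thick(X)$. Moreover $i_*\mathcal E\subset\langle i_*i^*X\rangle_1\subset\langle X\rangle_2$. With \eqref{eq:level}, we obtain $\thick(X)=\langle X\rangle_{2r}$.

Finally, $\Hom^j(X,i_*i^*X)=\Hom^j(i^*X,i^*X)$ is finite dimensional for all $j$. By \eqref{eq:level}, so is $\Hom^j(X,X)$. This contradicts Lemma~\ref{lem:level}.
\end{proof}

\section{The classification}\label{sec:classification}

We now state the main theorem. We treat the disc in Section~\ref{sec:disc} and the annulus in Section~\ref{sec:annulus}, and combine the two in Section~\ref{sec:proof}.

\begin{theorem}\label{thm:main}
Let $L\subset\bar Y$ be a closed connected exact Lagrangian and $H$ the image of $\pi=\pi_1(L)$ in $\pi_1(\bS)$. Then one of the following holds.
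\begin{enumerate}[(1)]
\item $H=1$, the manifold $L$ is a mod $2$ homology sphere, and $\pi$ has no nontrivial finite quotient. In the Fukaya category over $k$, $L$ is isomorphic to a shift of the matching sphere of an embedded arc joining two distinct points of $\Delta$.
\item $H\cong\Z$, the mod $2$ Betti numbers of $L$ are those of $S^1\times S^{n-1}$, and every finite quotient of $\pi$ factors through $H$. There is a simple closed curve $\gamma\subset\bS\setminus\Delta$ generating $H$ up to conjugacy, such that $L\cong i_*M_\gamma(\lambda)$ in $\per(G\otimes K)$ for some $\lambda\in k^\times$.
\end{enumerate}
\end{theorem}

\subsection{Lagrangians over a disc}\label{sec:disc}

Let $\bS$ be a disc, with $|\Delta|\geq2$. Then $\W(\bar Y)\simeq\per\Gamma$, where $\Gamma$ is the $n$-Calabi--Yau Ginzburg algebra of type $A_{|\Delta|-1}$, see \cite{KL24}. The cocores correspond to the projectives, and the standard chain of matching spheres to the simple modules.

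We use two results on $\D_{fd}(\Gamma)$. By \cite{AMY19}, every bounded $t$-structure has a heart of finite length, obtained from the standard heart by finitely many simple tilts. By \cite[Section 8]{KQ15}, the simple objects of these hearts are obtained from the standard ones by spherical twists and shifts. They are thus shifts of matching spheres, see \cite{KS02,Sei08}. The next lemma and its proof are adapted from \cite{HW22}.

\begin{lemma}\label{lem:semibrick}
Let $X_1,\dots,X_r\in\D_{fd}(\Gamma)$ satisfy $\Hom^{<0}(X_i,X_j)=0$ and $\dim\Hom^0(X_i,X_j)=\delta_{ij}$. Then they are simple objects of the heart of a bounded $t$-structure.
\end{lemma}

\begin{proof}
Suppose that $X=\bigoplus X_i$ has lowest and highest cohomology in degrees $a<b$, for some heart. A nonzero map $H^b(X)\to H^a(X)$ would give a nonzero element of $\Hom^{a-b}(X,X)$. So $H^a(X)$ is torsion-free for the torsion class generated by $H^b(X)$. After tilting at this class, $X$ has cohomology in degrees $[a+1,b]$. By induction, $X$ lies in a heart.

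Let $(\mathcal A,\mathcal B)$ be the torsion pair generated by $X$ in this heart. We claim that every nonzero map $f\colon T\to X_i$ with $T\in\mathcal A$ is surjective with kernel in $\mathcal A$, see also \cite{Asa20}. The object $T$ is filtered by quotients of the $X_j$. If $f$ is nonzero on the first step, then the resulting map $X_j\to X_i$ is invertible and $f$ splits. Otherwise we divide by the first step and use induction.

Now consider the tilted heart, which contains $\mathcal A$ and $\mathcal B[1]$. A simple subobject of $X_i$ lies in $\mathcal A$, since $\Hom(\mathcal B[1],X_i)=0$. By the claim, it maps onto $X_i$ in the tilted heart. So $X_i$ is simple.
\end{proof}

\begin{proposition}\label{prop:disc}
If $\bS$ is a disc, then $L$ is isomorphic to a shift of a matching sphere, and $\pi$ has no nontrivial finite quotient.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:maslov}, $L$ is graded. Lemma~\ref{lem:semibrick} applies to it by \eqref{eq:homs}, and gives the first claim. In particular, $L$ is a mod $2$ homology sphere.

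Let $E$ be a nontrivial simple local system of finite rank. Lemma~\ref{lem:semibrick} applies to the pair $L,L_E$, so their classes in the Grothendieck group are linearly independent. But the Euler characteristics of their Floer complexes with the cocores show that $[L_E]=\on{rk}(E)\,[L]$. So the trivial representation is the only simple finite dimensional representation of $\pi$. It has no self-extensions, since $H^1(L;k)=0$. The regular representation of any finite quotient is thus trivial.
\end{proof}

\subsection{Lagrangians over an annulus}\label{sec:annulus}

Let $\bS$ be an annulus and let $\pi\to H=\pi_1(\bS)$ be surjective. By Proposition~\ref{prop:base}, we can choose the grading so that $\mu=0$. We work over $k$, with gradings.

\begin{lemma}\label{lem:annulus}
Let $E$ be simple, of finite rank and generic. Then $L_E\cong i_*M$, where $M$ is a shift of a band $M_\gamma(\lambda)$. The curve $\gamma$ is simple with $w(\gamma)=0$, and $\lambda$ is transcendental. Moreover $i^*i_*M\cong M\oplus M[n-1]$.
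\end{lemma}

\begin{proof}
The object $L_E$ is indecomposable and has no endomorphisms of negative degree. So $t$ acts on it by zero, and
\[i_*i^*L_E\cong L_E\oplus L_E[n-1].\]
Hence $i^*L_E$ has at most two indecomposable summands, and $\Hom^{1-n}(i^*L_E,i^*L_E)=k$ by adjunction. By Corollary~\ref{cor:generic}, each summand is a band on a simple curve. Such a band has endomorphisms only in degrees $0$ and $1$, by Proposition~\ref{prop:homs}. There are therefore exactly two summands, and $L_E\cong i_*M$ for one of them.

Since $\Hom^n(M,M)=0$, the triangle \eqref{eq:triangle} splits. Thus $\Hom^0(M,M)=\Hom^{1-n}(i^*L_E,i^*L_E)=k$, and the band $M$ has rank one.
\end{proof}

\begin{proposition}\label{prop:annulus}
The mod $2$ Betti numbers of $L$ are those of $S^1\times S^{n-1}$, and every finite quotient of $\pi$ factors through $H$. Furthermore, the conclusion of Lemma~\ref{lem:annulus} holds for $L$ itself, with some $\lambda\in k^\times$ and with $\gamma$ homotopic in $\bS$ to the core of the annulus.
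\end{proposition}

\begin{proof}
Let $E,E'$ be simple, of finite rank and generic, with $L_E\cong i_*M$ and $L_{E'}\cong i_*M'$. Then
\begin{equation}\label{eq:amplitude}
H^*(L;\Hom(E,E'))\cong\Hom^*(M,M')\oplus\Hom^*(M,M')[1-n].
\end{equation}
Let $\xi$ be a generic character of $H$. The case $E=E'=\xi$ gives the Betti numbers.

If $E\not\cong E'$, the left side of \eqref{eq:amplitude} lies in degrees $[1,n-1]$, by Poincar\'e duality. The right side, if nonzero, occupies two degrees differing by $n-1$. So both sides vanish. By Proposition~\ref{prop:homs}, the curves of $M$ and $M'$ do not cross. Both have winding number zero. By (W1) they are homotopic in $\bS$ to the core, and by (W2) they coincide. We denote this curve by $\gamma$.

The eigenvalues of $E$ and $\xi$ are both transcendental, so some automorphism $\sigma$ of $k$ maps the second to the first. Then $L_E$ is a shift of $L_{\sigma\xi}$, whence $E\cong\sigma\xi$. Any simple local system of finite rank becomes generic after tensoring with a suitable character of $H$, as one sees from its determinant. All of them are therefore characters of $H$.

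For a nontrivial character $\chi$ of $H$, choose $\xi$ such that $\xi\chi$ is also generic. The above shows that $H^*(L;\chi)=0$. We also have $\dim H^1(L;k)=1$. Inflation from $H$ to $\pi$ is thus bijective on $\on{Ext}^1$ between simple representations. As $\on{Ext}^2$ vanishes for $H\cong\Z$, the five lemma gives the same for all finite dimensional representations of $H$. By induction on the length, every finite dimensional representation of $\pi$ factors through $H$. This applies to the regular representations of the finite quotients.

Finally, $L$ is obtained from $L_\xi$ by tensoring with $\xi^{-1}$. By Lemma~\ref{lem:natural}(1), this only changes the eigenvalue of the band.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lift $L$ to $L_1\subset Y_1$ as in Lemma~\ref{lem:lift}. By Proposition~\ref{prop:base}, $\bS_1$ is a disc or an annulus. The statements about $\pi$ and about the Betti numbers follow from Propositions~\ref{prop:disc} and~\ref{prop:annulus}. It remains to descend the curves to $\bS$.

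\medskip\noindent\textbf{Case 1: $H=1$.}
The Lagrangian $L_1$ is isomorphic to a shift of the matching sphere $S_{\tilde\delta}$ of an arc $\tilde\delta$ in the universal cover of $\bS$. Floer strips lift to the cover, so
\[HF^*(L,L)=\bigoplus_{h\in\pi_1(\bS)}HF^*(L_1,hL_1).\]
The term $h=1$ is already $H^*(L;k)$, so all others vanish. By \cite[Theorem 1.3]{KS02}, the rank of $HF^*(S_{\tilde\delta},S_{h\tilde\delta})$ is twice the geometric intersection number of the two arcs, where common endpoints count one half. Take $\tilde\delta$ geodesic for a hyperbolic metric on $\bS\setminus\Delta$. Its translates are then pairwise disjoint, and it projects to an embedded arc $\delta$ with distinct endpoints. Floer triangles also lift, so mutually inverse isomorphisms between $L_1$ and $S_{\tilde\delta}$ descend to mutually inverse isomorphisms between $L$ and $S_\delta$.

\medskip\noindent\textbf{Case 2: $H\cong\Z$.}
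We work over $K$. By Proposition~\ref{prop:annulus}, $L_1\cong i_*M_{\gamma_1}(\lambda)$. Let $M$ be the induction of $M_{\gamma_1}(\lambda)$ along $p$. By Lemma~\ref{lem:natural}(2), we have $L\cong i_*M$ and $i^*i_*M\cong M\oplus M$. Write the image of $\gamma_1$ in $\bS\setminus\Delta$ as the $j$-th power of a primitive curve $\gamma$. Then $M=M_\gamma(V)$ for a cyclic $K[z^{\pm1}]$-module $V$ of rank $j$. Counting ranks over $K$, we get
\[4=\on{rk}\Hom^*(L,L)=2\on{rk}\Hom^*(M,M).\]
By Proposition~\ref{prop:homs}(2), $\Hom^*(M,M)$ has a summand of rank $2j$. So $j=1$, and the same proposition shows that $\gamma$ is simple. It generates $H$, since $\gamma_1$ is homotopic to the core of $\bS_1$.
\end{proof}

\begin{corollary}\label{cor:3}
If $n=3$, then $L$ is diffeomorphic to $S^3$ or to an $S^2$-bundle over $S^1$, and $\pi_1(L)\to\pi_1(\bar Y)$ is injective.
\end{corollary}

\begin{proof}
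Fundamental groups of closed $3$-manifolds are residually finite, by Hempel's theorem and geometrization, see \cite{AFW15}. By Theorem~\ref{thm:main}, every finite quotient of $\pi$ factors through $H$. Hence $\pi\cong H$, which is trivial or infinite cyclic. By the prime decomposition and the Poincar\'e conjecture, a closed $3$-manifold with such a fundamental group is $S^3$ or an $S^2$-bundle over $S^1$.
\end{proof}

\end{document}
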